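\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\frk}{\operatorname{frk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\newtheorem*{rem}{Remark}

\begin{document}

\title{Free derivation modules and finite monodromy\\ on $F$-singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

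\begin{abstract}
We prove two theorems by counting the free summands of twisted Frobenius direct images. The first settles the Lipman--Zariski problem for normal $F$-pure singularities, in every dimension and every characteristic $p>0$. Such a singularity has a free module of derivations exactly when its reflexive differentials have a basis of logarithmic forms, and it is then smooth unless its local class group has an element of order $p$. The second concerns a strongly $F$-regular singularity $R$. The reflexive modules whose Frobenius pullbacks are all maximal Cohen--Macaulay are precisely the modules of covariants of one finite linearly reductive group scheme, whose order is at most the reciprocal of the $F$-signature. It follows that, on a finite cover of $R$, torsors under all finite group schemes extend across codimension two. This removes the solvability hypothesis from a theorem of Carvajal-Rojas. We also show that stratified bundles on the regular locus have finite monodromy, and that $R$ is a linearly reductive quotient singularity if and only if every $\End_R(R^{1/q})$ is maximal Cohen--Macaulay.
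\end{abstract}

Fix an algebraically closed field $k$ of characteristic $p>0$, and let $q=p^e$ range over the powers of $p$. We let $(R,\m)$ be a complete normal local domain of dimension $d\geq 2$, with coefficient field $k$ and fraction field $K$. The ring $R$ is \emph{$F$-pure} if $R\to R^{1/p}$ splits. The Lipman--Zariski problem asks when a singularity with a free module of derivations must be smooth. In characteristic zero this is so for klt singularities \cite{GKKP} and for log canonical ones \cite{Druel,GK}. Those proofs work on a resolution of singularities. The $F$-pure singularities are the counterpart of the log canonical ones in characteristic $p$, but here resolutions are not available, the extension theorems for differential forms can fail \cite{Graf1}, and Lipman's example $xy=z^p$ is $F$-pure with free derivations \cite{Lipman65}. Graf \cite{Graf2} has obtained positive results for surfaces. We know of no corresponding result for $F$-pure singularities in higher dimension.

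Our first theorem shows that the only obstruction is $p$-torsion in the class group. It also describes the singular examples: they are the rings whose reflexive differentials have a basis $df_1/f_1,\dots,df_d/f_d$. This is a local and singular companion to the theorem of Mehta and Srinivas on ordinary projective manifolds with trivial tangent bundle \cite{MS}.

For the second theorem we take $R$ to be strongly $F$-regular. Huneke and Leuschke \cite{HL} introduced the \emph{$F$-signature} $s(R)$, the limiting proportion of free summands in $R^{1/q}$. Carvajal-Rojas, Schwede and Tucker \cite{CRST} used it to bound the \'etale fundamental group of the regular locus, and Polstra \cite{Polstra} and Martin \cite{Martin} bounded the torsion in the class group. Carvajal-Rojas \cite{CR} constructed a finite cover of $R$ on which torsors extend across codimension two, for finite group schemes with solvable identity component. The case of an arbitrary finite group scheme was left open. We settle it by classifying the reflexive modules whose Frobenius pullbacks stay maximal Cohen--Macaulay (MCM). The same method gives finite monodromy for stratified bundles. In characteristic zero the corresponding statement for flat bundles follows from Braun's finiteness theorem \cite{Braun}; see also \cite{GKP}.

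The proofs rest on the two ideas of \cite{HL}. One is to count free summands under Frobenius. We count them in $\Hom_R(E,R^{1/q})$, and the answer turns out to be the number of copies of $E$ in $R^{1/q}$. The other is the pigeonhole argument in the first theorem of \cite{HL}: a sequence of modules drawn from finitely many isomorphism classes must repeat, and a repetition has strong consequences. We apply it to sequences of Frobenius pullbacks.

\section{Free derivations}

Modules are finitely generated, and they satisfy the Krull--Schmidt theorem. An open subset of $\Spec R$ is \emph{big} if its complement has codimension at least two. We write $U$ for the regular locus. A map of reflexive modules is an isomorphism if it is one at each prime of height one, and we use this without comment.

Put $E\boxtimes N=(E\otimes_RN)^{**}$. If $R\subseteq T$ is a finite extension of normal domains and $E$ is reflexive, then $E_T=E\boxtimes T$ is a reflexive $T$-module. The functor $E\mapsto E_T$ is transitive, and it commutes with $\boxtimes$, with $\Hom$, and with reflexive symmetric powers. Let $E^{[q]}$ be the reflexive hull of the pullback of $E$ along the $e$th Frobenius map, and let $N^{1/q}$ be the direct image of $N$ along that map. Then
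\begin{equation}\label{proj}
(E^{[q]})^{1/q}\cong E\boxtimes R^{1/q}
\qquad\text{and}\qquad (E^{[q]})_T\cong (E_T)^{[q]}.
\end{equation}

For an indecomposable $E$, let $n_E(N)$ be the number of copies of $E$ in a decomposition of $N$. The \emph{free rank} of $N$ is $\frk N=n_R(N)$. It is the $k$-codimension in $N$ of
\[
I_R(N)=\{x\in N: \psi(x)\in\m\text{ for all }\psi\in N^*\}.
\]
Set $a_q=\frk R^{1/q}$. Tucker \cite[Theorem 4.11]{Tucker} proved that, for every module $N$,
\begin{equation}\label{tucker}
\lim_{q\to\infty}\frac{\frk N^{1/q}}{q^d}=\rank(N)\,s(R).
\end{equation}
We have $0\leq s(R)\leq1$, and $s(R)>0$ exactly when $R$ is strongly $F$-regular \cite{AL}. In that case $R$ is Cohen--Macaulay, and $s(R)=1$ exactly when $R$ is regular \cite{HL}.

Finally, $\Omega_R^{**}$ denotes the reflexive hull of $\Omega_{R/R^p}$. It has rank $d$, and its dual is $\Der_k(R)$.

\begin{thm}\label{LZ}
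Let $R$ be $F$-pure. The following are equivalent:
\newline (1) $\Der_k(R)$ is a free $R$-module;
\newline (2) $\Omega_R^{**}$ has a basis $df_1/f_1,\dots,df_d/f_d$ with $f_i\in K^\times$.
\newline When they hold, the group $\Lambda=\{L\in\Cl(R):pL=0\}$ has finite order $p^\rho$ with $\rho\leq d$, and
\[
R^{1/p}\cong\bigoplus_{L\in\Lambda}L^{\oplus p^{d-\rho}}.
\]
In particular, if $\Der_k(R)$ is free and $\Cl(R)$ has no element of order $p$, then $R$ is regular.
\end{thm}

We need three preliminary results. The first is modeled on a lemma of Benson and Carlson for group representations \cite{BC}. The trace of an endomorphism of a reflexive module is computed over $K$, and it lies in $R$ by normality.

\begin{lem}\label{trace}
Let $E$ and $N$ be reflexive, with $E$ indecomposable. Every noninvertible endomorphism of $E$ has trace in $\m$. Moreover,
\[
\frk(E^*\boxtimes N)=
\begin{cases} n_E(N)&\text{if }p\nmid\rank E,\\ 0&\text{if }p\mid\rank E.\end{cases}
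\]
\end{lem}

\begin{proof}
The ring $\End(E)$ is local with residue field $k$. If $\nu$ is in its radical, then some power of $\nu$ lies in $\m\End(E)$. Hence the eigenvalues of $\nu$ belong to the maximal ideal of the integral closure of $R$ in a splitting field, and $\tr\nu\in\m$. So for $u\in\End(E)$ with residue $\bar u\in k$ we have
\begin{equation}\label{tr}
\tr u\equiv(\rank E)\,\bar u \pmod{\m}.
\end{equation}
Now $E^*\boxtimes N=\Hom(E,N)$, and the trace identifies its dual with $\Hom(N,E)$. Its free rank is therefore the rank of the $k$-valued pairing $(\beta,\alpha)\mapsto\tr(\beta\alpha)\bmod\m$. The pairing $(\beta,\alpha)\mapsto\overline{\beta\alpha}$ has rank $n_E(N)$. Compare the two by (\ref{tr}).
\end{proof}

The next result is the main step. Dividing a tensor category by its radical is a familiar device \cite{AK}. The point here is that a Frobenius splitting supplies a fiber functor on the quotient.

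\begin{prop}\label{split}
Let $R$ be $F$-pure, and let $E$ be a reflexive module such that $E^{[q]}$ is free for some $q$. Then $E$ is a direct sum of reflexive modules of rank one, whose classes are killed by $q$.
\end{prop}

\begin{proof}
Put $T=R^{1/q}$, and choose an $R$-linear map $\varphi:T\to R$ with $\varphi(1)=1$. Let $\mathcal C$ be the category of reflexive modules $M$ such that $M_T$ is free over $T$. It is closed under sums, summands, duals and $\boxtimes$. It is a rigid symmetric tensor category, because the duality identities can be checked over $K$. The functor
\[
\omega(M)=M_T\otimes_Tk
\]
is a $k$-linear symmetric tensor functor to vector spaces, and $\dim\omega(M)=\rank M$.

We claim that a map $f:M\to M'$ between indecomposable objects of $\mathcal C$ is an isomorphism if and only if $\omega(f)\neq0$. One direction is clear. If $\omega(f)\neq 0$, then the matrix of $f_T$ has a unit entry. So there is an element
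\[
g\in\Hom_T(M'_T,M_T)=\Hom(M',M)\boxtimes T
\]
with $\tr(gf_T)=1$. Put $g_0=(1\boxtimes\varphi)(g)\in\Hom(M',M)$. Then $\tr(g_0f)=\varphi(1)=1$, so $g_0f$ is invertible by Lemma~\ref{trace}. Thus $f$ is a split injection into an indecomposable module, and the claim follows.

Let $\overline{\mathcal C}$ be the quotient of $\mathcal C$ by the tensor ideal of maps killed by $\omega$. By the claim, each indecomposable module has endomorphism ring $k$ in $\overline{\mathcal C}$, and there are no nonzero maps between nonisomorphic ones. So $\overline{\mathcal C}$ is a semisimple abelian rigid tensor category. Its simple objects are the indecomposable modules, and $\omega$ is exact and faithful on it. By Tannaka duality \cite[Theorem 2.11]{DM}, $\omega$ identifies $\overline{\mathcal C}$ with the category of finite-dimensional representations of an affine group scheme $\mathcal G$ over $k$.

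We may assume that $E$ is indecomposable. Put $V=\omega(E)$, and let $\mathcal G_V$ be the image of $\mathcal G$ in $\operatorname{GL}(V)$. The rule $r\otimes x\mapsto rx^q$ defines a map
\[
\iota:E^{[q]}\longrightarrow(\Sym^qE)^{**}
\]
in $\mathcal C$. The natural map from $E^{\boxtimes q}$ to the target identifies $\omega((\Sym^qE)^{**})$ with $\Sym^qV$ as a representation of $\mathcal G$. After base change to $T$, the map $\iota$ becomes the $q$th power map of the free module $E_T$. Hence the image of $\omega(\iota)$ is the span of the $q$th powers in $\Sym^qV$.

Since $E^{[q]}$ is free, $\mathcal G$ acts trivially on that span. In other words, the matrix coordinates on $\mathcal G_V$ satisfy $g_{ij}^q=\delta_{ij}$. Thus $\mathcal G_V$ is infinitesimal. It is also linearly reductive, being a quotient of $\mathcal G$. By Nagata's theorem \cite[IV, \S3, 3.6]{DG}, a connected linearly reductive group scheme over $k$ is diagonalizable. The simple representation $V$ therefore has dimension one, and $\rank E=1$. Finally, the class of $E^{[q]}$ is $q$ times the class of $E$.
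\end{proof}

The third result collects facts about covers which are due in substance to \cite{CRST} and \cite{CR}. We include the proofs, as we need to keep track of some choices. Consider the following condition on a module-finite local $R$-algebra $(S,\n)$ with residue field $k$:
\begin{equation}\tag{$\dagger$}
\Hom_R(S,R)\text{ is free over }S\text{ on an element }\pi\text{ with }\pi(1)=1\text{ and }\pi(\n)\subseteq\m .
\end{equation}
Extend each height one valuation of $R$ to $K^{1/q}$. Let $\Gamma_q$ be the group of elements of $(K^{1/q})^\times$ whose divisor has integer coefficients. Taking divisors gives a homomorphism $\Gamma_q/K^\times\to\Cl(R)$.

\begin{lem}\label{cover}
(1) If $S$ satisfies $(\dagger)$, then $I_S(N)=I_R(N)$ and $\frk_SN=\frk_RN$ for every $S$-module $N$. If $S$ is also a normal domain, then $s(S)=\rank_R(S)\,s(R)$.
\newline (2) Let $R$ be $F$-pure, and let $\Lambda\subseteq\Cl(R)$ be a finite subgroup killed by $q$. There is a homomorphism $\sigma:\Lambda\to\Gamma_q/K^\times$ lifting the inclusion. For any such $\sigma$, choose $f_\lambda\in\sigma(\lambda)$ and put $S_\lambda=Kf_\lambda\cap R^{1/q}$. Then $S=\bigoplus_{\lambda\in\Lambda}S_\lambda$ is a normal local subring of $R^{1/q}$ satisfying $(\dagger)$. The module $S_\lambda$ has class $\lambda$ and becomes free over $S$. Over $U$, the scheme $\Spec S$ is a torsor under the diagonalizable group $D(\Lambda)$.
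\end{lem}

\begin{proof}
(1) The map $\psi\mapsto\pi\psi$ is a bijection $\Hom_S(N,S)\to\Hom_R(N,R)$. If every $\psi$ sends $x$ into $\n$, then every $\pi\psi$ sends $x$ into $\m$. If some $\psi$ sends $x$ to a unit, we may arrange that $\psi(x)=1$, and then $\pi\psi(x)=1$. So $I_S(N)=I_R(N)$, and the free ranks agree. Take $N=S^{1/q}$ and use (\ref{tucker}) to get the last assertion.

(2) Write $\Lambda$ as a sum of cyclic groups. If a generator $[D]$ has order $p^j$ and $p^jD=\dv f$, send it to the class of $f^{1/p^j}$. This defines $\sigma$.

For any $\sigma$ we have $S_\lambda\cong R(\dv f_\lambda)$. At a prime of height one, $S_\lambda$ is generated by a unit of the localization of $R^{1/q}$. So multiplication gives isomorphisms $S_\lambda\boxtimes S_\mu\cong S_{\lambda+\mu}$. For the moment, regard $S=\bigoplus S_\lambda$ as an abstract graded algebra with a map to $R^{1/q}$. The isomorphisms show that $\Hom_R(S,R)$ is free on the projection $\pi$ onto $S_0=R$, and that $S_\lambda\boxtimes S\cong S$. They also give the torsor property over $U$, where all the $S_\lambda$ are invertible.

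Since $S^q\subseteq R$, the ring $S$ is local. For $\lambda\neq0$ the module $S_\lambda$ is not free, so $S_\lambda S_{-\lambda}\subseteq\m$. Hence $\n=\m\oplus\bigoplus_{\lambda\neq0}S_\lambda$, and $(\dagger)$ holds. By $F$-purity and (1), we have $1\notin I_R(R^{1/q})=I_S(R^{1/q})$. So $S\to R^{1/q}$ is a split injection of $S$-modules, and $S$ is a normal domain.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{LZ}]
Clearly (2) implies (1). Assume (1), and put $T=R^{1/p}$. Since $T\cong R$ as a ring, $\Der_R(T)$ has a $T$-basis $\partial_1,\dots,\partial_d$.

At a prime of height one, $T$ is regular and has a $p$-basis over $R$. There the order filtration on $\End_R(T)$ has associated graded ring $\Sym(\Der_R(T))$ modulo the $p$th powers of the derivations. Therefore the operators
\begin{equation}\label{pbw}
\partial_1^{c_1}\cdots\partial_d^{c_d},\qquad 0\leq c_i<p,
\end{equation}
form a basis of $\End_R(T)$ as a left $T$-module, first in codimension one and hence globally. But $\End_R(T)=(T^*)_T$. Thus $(T^*)^{[p]}$ is free. By Proposition~\ref{split}, $T^*$ is a direct sum of rank one modules with classes in $\Lambda$, and so is $T$.

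For every $L\in\Lambda$ we have $L^*\boxtimes T\cong T$. Lemma~\ref{trace} then gives $n_L(T)=\frk T=a_p\geq1$. So $\Lambda$ is finite and $|\Lambda|\,a_p=p^d$, which is the stated decomposition. If $\Lambda=0$, then $T$ is free, and $R$ is regular by Kunz's theorem \cite{Kunz}.

It remains to prove (2). Let $S\subseteq T$ be the ring attached to $\Lambda$ by Lemma~\ref{cover}. Both the rank and the free rank of $T$ over $S$ equal $p^{d-\rho}$. So $T$ is free over $S$, and $I:=I_R(T)=I_S(T)=\n T$.

The ideal $I$ is stable under $\End_R(T)$. Any element outside $I$ is sent to $1$ by some member of $\End_R(T)$. In view of (\ref{pbw}), the algebra $T/I$ has no nonzero proper ideal stable under the $\partial_i$. By Harper's theorem \cite{Harper}, a finite-dimensional local $k$-algebra with no nonzero proper ideal stable under all derivations has the form $k[x_1,\dots,x_t]/(x_1^p,\dots,x_t^p)$. Comparing dimensions gives $t=d-\rho$. Lift the $x_i$ to the maximal ideal of $T$. Their monomials with exponents less than $p$ form an $S$-basis of $T$.

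Let $\lambda_1,\dots,\lambda_\rho$ be a basis of $\Lambda$, and let $\p$ be a height one prime of $R$. The module $(S_{\lambda_j})_\p$ is generated by a unit $u_j=g_jf_{\lambda_j}$ of $T_\p$, with $g_j\in K$. Then $u_1,\dots,u_\rho,x_1,\dots,x_t$ is a $p$-basis of $T_\p$ over $R_\p$, so its differentials form a basis of $(\Omega_{T/R})_\p$. Since $dg_j=0$, we have $du_j/u_j=df_{\lambda_j}/f_{\lambda_j}$, independently of $\p$. The forms
\[
\frac{df_{\lambda_j}}{f_{\lambda_j}}\quad(1\leq j\leq\rho),\qquad\frac{d(1+x_i)}{1+x_i}\quad(1\leq i\leq t)
\]
are therefore a basis of $\Omega_{T}^{**}$. Transport them along $T\cong R$.
\end{proof}

\begin{cor}
Let $X$ be a normal $F$-pure variety over $k$ with locally free tangent sheaf. A closed point $x\in X$ is smooth if and only if $\Cl(\widehat{\mathcal O}_{X,x})$ has no element of order $p$.
\end{cor}

\begin{proof}
Normality and $F$-purity pass to the completion, and $\Omega_{R/R^p}$ commutes with completion. Apply Theorem~\ref{LZ}, and recall that regular local rings are factorial.
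\end{proof}

\begin{cor}\label{large}
If $\Der_k(R)$ is free and $s(R)>1/p$, then $R$ is regular.
\end{cor}

\begin{proof}
The ring $R$ is strongly $F$-regular, hence $F$-pure. Lemma~\ref{cover} gives $|\Lambda|\,s(R)=s(S)\leq1$, so $\Lambda=0$.
\end{proof}

\section{Finite monodromy}

From now until the examples, $R$ is strongly $F$-regular. We use three published results.

First, the \'etale fundamental group $H$ of $U$ is finite of order prime to $p$ \cite{CRST}. By purity of the branch locus, it is also the fundamental group of every big open subset of $U$. Let $R'$ be the normalization of $R$ in the universal cover of $U$.

Second, a vector bundle isomorphic to one of its own iterated Frobenius pullbacks is trivialized by a finite \'etale cover \cite{LS}. Hence, for a reflexive module $N$,
\begin{equation}\label{ls}
N^{[q]}\cong N\text{ for some }q>1\quad\Longrightarrow\quad N_{R'}\text{ is free}.
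\end{equation}

Third, there is a power $q_0$ of $p$ such that $N^{1/q_0}$ has a free summand for every nonzero MCM module $N$ \cite{Polstra}.

\begin{thm}\label{main}
There is a finite linearly reductive group scheme $G$ acting on a strongly $F$-regular complete local domain $(S,\n)$, with the following properties. The ideal $\n$ is $G$-stable, $S^G=R$, and $\Spec S$ is a $G$-torsor over $U$. For a reflexive $R$-module $E$, the following are equivalent:
\newline (1) $E^{[q]}$ is MCM for every $q$;
\newline (2) the modules $E^{[q]}$ lie in finitely many isomorphism classes;
\newline (3) $E_S$ is a free $S$-module;
\newline (4) $E\cong(S\otimes_kV)^G$ for a representation $V$ of $G$.
\newline There are only finitely many indecomposable such modules $E_1,\dots,E_t$. If $r_i=\rank E_i$, then
\[
\lim_{q\to\infty}\frac{n_{E_i}(R^{1/q})}{q^d}=r_i\,s(R)
\qquad\text{and}\qquad
\sum_ir_i^2=|G|=\frac{s(S)}{s(R)}\leq\frac1{s(R)}.
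\]
\end{thm}

We call a module satisfying these conditions a \emph{module of covariants}. For the invariants of a finite group of order prime to $p$ acting on a regular ring, the limit formula is due to Hashimoto and Nakajima \cite{HN}. The case of modules of rank one is close to the results of \cite{Polstra,Martin}.

\begin{proof}
We begin by constructing $S$. The extension $R\subseteq R'$ is \'etale in codimension one, so it satisfies $(\dagger)$ with $\pi=|H|^{-1}\operatorname{Tr}$. By Lemma~\ref{cover}, $s(R')>0$, and so $R'$ is strongly $F$-regular.

Let $\Lambda$ be the $p$-primary torsion subgroup of $\Cl(R')$. By Lemma~\ref{trace}, each class killed by $q$ occurs exactly $a_q(R')$ times in $(R')^{1/q}$. There are thus at most $q^d/a_q(R')$ such classes. This number is bounded as $q$ grows, so $\Lambda$ is finite.

Choose $q$ killing $\Lambda$, and choose $\sigma$ as in Lemma~\ref{cover} for the ring $R'$. The group $H$ acts on the source and the target of $\sigma$, both of which are killed by $q$. Since $p\nmid|H|$, we can average $\sigma$ and assume that it is $H$-equivariant. Let $S$ be the resulting ring. Then $hS_\lambda=S_{h\lambda}$ for $h\in H$, so the linearly reductive group scheme $G=D(\Lambda)\rtimes H$ acts on $S$. This action preserves $\n$, has invariant ring $R$, and is a torsor over $U$. Condition $(\dagger)$ is preserved by composition, so it holds for $R\subseteq S$. Hence $s(S)=|G|\,s(R)>0$.

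Proposition~\ref{split}, applied over $R'$, and Lemma~\ref{cover} give the implication
\begin{equation}\label{key}
(E_{R'})^{[q]}\text{ is free for some }q\quad\Longrightarrow\quad E_S\text{ is free}.
\end{equation}

Assume (1), and let $M$ be an indecomposable summand of some $E^{[q]}$. Then $M^{[q_0]}$ is a nonzero MCM module. By (\ref{proj}) and the choice of $q_0$, the module $M\boxtimes R^{1/q_0}$ has a free summand. Lemma~\ref{trace} shows that $M^*$ is a summand of $R^{1/q_0}$. This leaves finitely many possibilities for $M$. As the $E^{[q]}$ all have the same rank, (2) follows.

Assume (2). Then $E^{[q]}\cong E^{[q']}$ for some $q<q'$. By (\ref{ls}), the module $E^{[q]}$ becomes free over $R'$. Now (\ref{key}) gives (3).

Assume (3). Each $(E^{[q]})_S$ is free by (\ref{proj}). Since $R\to S$ splits, $E^{[q]}$ is an $R$-summand of a free $S$-module. The ring $S$ is Cohen--Macaulay, so (1) holds.

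Next, (4) implies (3) by descent along the torsor. Conversely, suppose that $E_S$ is free. It carries a semilinear $G$-action with invariants $E$. By linear reductivity, the surjection from $E_S$ to $V=E_S/\n E_S$ splits $G$-equivariantly. Nakayama's lemma gives $E_S\cong S\otimes_kV$, and (4) follows.

Finally, let $E$ be an indecomposable module of covariants, of rank $r$. Lemma~\ref{cover} gives $\frk_R(E^*\boxtimes S)=\frk_S(E^*)_S=r$. By Lemma~\ref{trace}, $p\nmid r$ and $n_E(S)=r$. The $R$-module $S$ itself satisfies (3), by the torsor property. Hence there are finitely many such modules $E_i$, and $S\cong\bigoplus E_i^{\oplus r_i}$. This gives $|G|=\sum r_i^2$. Lemma~\ref{trace} and (\ref{proj}) also give
\[
n_E(R^{1/q})=\frk\bigl((E^*)^{[q]}\bigr)^{1/q}.
\]
The modules $(E^*)^{[q]}$ have rank $r$ and lie in finitely many isomorphism classes. So the limit formula follows from (\ref{tucker}).
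\end{proof}

The first application is the extension of torsors.

\begin{cor}\label{torsors}
Let $G'$ be any finite group scheme over $k$.
\newline (1) Every $G'$-torsor over a big open subset of $\Spec R$ extends, after pullback, to a $G'$-torsor over $\Spec S$.
\newline (2) There is a strongly $F$-regular finite local extension $R\subseteq R^\star$, independent of $G'$ and of degree at most $1/s(R)$, such that every $G'$-torsor over a big open subset of $\Spec R^\star$ extends over $\Spec R^\star$.
\end{cor}

\begin{proof}
(1) Let $P\to W$ be the torsor. We may assume that $W\subseteq U$. The module $A=\Gamma(P,\mathcal O_P)$ is reflexive. The preimage $W'$ of $W$ in $\Spec R'$ is simply connected, so over $W'$ the torsor reduces to a torsor $P_0$ under the identity component of $G'$.

For large $q$, the $q$th power of every function on $P_0$ is invariant. Hence the $e$th Frobenius map of $W'$ factors through $P_0$, and the pullback of $P$ along it is a trivial torsor. Thus $(A_{R'})^{[q]}$ is free, and $A_S$ is free by (\ref{key}).

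The multiplication and the coaction extend to $A_S$ by reflexivity. The torsor map
\[
A_S\otimes_SA_S\longrightarrow A_S\otimes_k\mathcal O(G')
\]
is a map of free $S$-modules which is an isomorphism in codimension one. So it is an isomorphism, and $\Spec A_S$ is the required torsor.

(2) Apply Theorem~\ref{main} to $R$, then to $S$, and continue. Each step multiplies the $F$-signature by the degree, and the $F$-signature never exceeds $1$. So we reach a ring $R^\star$, of degree at most $1/s(R)$ over $R$, whose group is trivial. Apply (1) to $R^\star$.
\end{proof}

\begin{rem}
If $s(R)>1/p$, then $G=H$ and $R^\star=R'$. The $F$-signatures of the reductions modulo $p$ of a complex singularity of klt type are bounded away from zero \cite{AA,LP}. So this observation and Corollary~\ref{large} apply to those reductions for all large $p$.
\end{rem}

A \emph{stratified bundle} on a big open set $W\subseteq U$ is a sequence of vector bundles $\mathcal E_0,\mathcal E_1,\dots$ with isomorphisms $F^*\mathcal E_{n+1}\cong\mathcal E_n$. These objects play the role of flat bundles in characteristic $p$ \cite{Gieseker}. A stratified bundle is \emph{trivial} if the $\mathcal E_n$ have bases compatible with the isomorphisms.

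\begin{cor}\label{strat}
Every stratified bundle on $W$ becomes trivial on the finite \'etale cover $W'\subseteq\Spec R'$. In particular, it has finite monodromy of order at most $1/s(R)$.
\end{cor}

\begin{proof}
Let $N_n=\Gamma(W,\mathcal E_n)$. By (\ref{tucker}), there are $\varepsilon>0$ and $n_0$ such that $\frk N^{1/q}\geq\varepsilon q^d$ for every $q\geq p^{n_0}$ and every nonzero summand $N$ of $N_0$. Put $s_0=\inf_qa_q/q^d$, which is positive.

Let $M$ be an indecomposable summand of $N_n$ with $n\geq n_0$, and set $q=p^n$. Then $M^{[q]}$ is a summand of $N_0$. So (\ref{proj}) and Lemma~\ref{trace} give $n_{M^*}(R^{1/q})\geq\varepsilon q^d$. For $q'\geq q$, the module $R^{1/q'}$ has $a_{q'/q}$ copies of $R^{1/q}$ as a summand. Hence
\[
n_{M^*}(R^{1/q'})\geq\varepsilon s_0\,(q')^d .
\]
As $R^{1/q'}$ has rank $(q')^d$, at most $1/(\varepsilon s_0)$ isomorphism classes of modules $M$ can occur, over all $n\geq n_0$.

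It follows that there are arbitrarily large $n<n'$ with $N_n\cong N_{n'}$. For such $n$, the module $(N_n)_{R'}$ is free by (\ref{ls}). Taking Frobenius pullbacks, we see that it is free for every $n$. So the stratified bundle extends to $\Spec R'$.

Let $\m'$ be the maximal ideal of $R'$. Since $k$ is perfect, we can choose bases $b_n$ of $(N_n)_{R'}$ with $F^*b_{n+1}\equiv b_n$ modulo $\m'$. For fixed $n$, consecutive terms of the sequence $(F^j)^*b_{n+j}$ then agree modulo $(\m')^{p^j}$. The limits of these sequences are compatible bases.
\end{proof}

Condition (1) of Theorem~\ref{main} can be weakened to an asymptotic one. We write $\ell$ for length.

\begin{cor}
Let $E$ be reflexive and locally free on the punctured spectrum. Then $E$ is a module of covariants if and only if $\ell(H^i_\m(E^{[q]}))=o(q^d)$ for all $i<d$.
\end{cor}

\begin{proof}
One direction is clear. For the other, suppose that $H^i_\m(E^{[q']})\neq0$ for some $q'$ and some $i<d$. By (\ref{proj}), the module $(E^{[q'q]})^{1/q}$ has $a_q$ copies of $E^{[q']}$ as a summand. Hence $\ell(H^i_\m(E^{[q'q]}))\geq a_q$, which is not $o(q^d)$.
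\end{proof}

Call $R$ a \emph{linearly reductive quotient singularity} if it is the invariant ring of a finite linearly reductive subgroup scheme of $\operatorname{GL}_d$ acting on $k[[x_1,\dots,x_d]]$, freely in codimension one. Toda and Yasuda \cite{TY} studied the rings $\End_R(R^{1/q})$ as noncommutative resolutions of tame quotient singularities. We now show that the Cohen--Macaulay property of these rings characterizes quotients.

\begin{cor}\label{quotient}
The following are equivalent:
\newline (1) $R$ is a linearly reductive quotient singularity;
\newline (2) $\End_R(R^{1/q})$ is MCM for every $q$;
\newline (3) $R^{1/q}$ is a module of covariants for every $q$;
\newline (4) $S$ is regular.
\end{cor}

\begin{proof}
Assume (1), and let $P$ be the power series ring. The proof of Corollary~\ref{torsors} shows that $P$ is a module of covariants over $R$. The module $R^{1/q}$ is a summand of $P^{1/q}\cong P^{\oplus q^d}$, so (3) holds.

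If (3) holds, then $\End_R(R^{1/q})$ becomes free over $S$, which gives (2). Conversely, assume (2). For all $q$ and $q'$, the module $(R^{1/q})^*\boxtimes R^{1/q'}$ is a summand of $\End_R(R^{1/q''})$, where $q''=\max(q,q')$. By (\ref{proj}), all Frobenius pullbacks of $(R^{1/q})^*$ are MCM. This gives (3).

If (3) holds, then $q^d=\sum r_i\,n_{E_i}(R^{1/q})$. Dividing by $q^d$ and passing to the limit, we get $1=s(R)\sum r_i^2=s(S)$. So $S$ is regular. Finally, if $S$ is regular, a $G$-equivariant splitting of $\n\to\n/\n^2$ linearizes the action, and (1) follows.
\end{proof}

\begin{rem}
When $d=2$, every reflexive module is MCM, so condition (2) always holds. We recover the theorem of Liedtke, Martin and Matsumoto \cite{LMM} that strongly $F$-regular surface singularities are linearly reductive quotients, with no use of their classification. In that case the $E_i$ are all the indecomposable MCM modules, and $\sum r_i^2=1/s(R)$.
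\end{rem}

The last application concerns quotients by foliations. For quotients of surfaces by a single vector field, compare Hara and Sawada \cite{HS}.

\begin{cor}\label{foliation}
Let $T=k[[x_1,\dots,x_d]]$, and let $R$ be a normal ring with $T^p\subseteq R\subseteq T$. Suppose that $R$ is $F$-pure and that $\Der_R(T)$ is free over $T$. Then $R$ is the invariant ring of an infinitesimal diagonalizable group acting linearly on a power series ring.
\end{cor}

\begin{proof}
Since $T\subseteq R^{1/p}$, the ring $R$ is a direct summand of $T$. It is therefore strongly $F$-regular \cite{HH}. At primes of height one both rings are regular, so $T$ has a $p$-basis over $R$ there \cite{KN}. The argument for (\ref{pbw}) shows that $(T^*)_T$ is free. Hence $T^{[p]}$ is free, and $T$ is a module of covariants over $R$ by (\ref{key}). So is its summand $R^{1/q}\subseteq T^{1/q}\cong T^{\oplus q^d}$, for every $q$. By Corollary~\ref{quotient}, $S$ is regular. The map $\Spec T\to\Spec R$ is a universal homeomorphism, so $H$ is trivial by purity. Thus $G=D(\Lambda)$.
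\end{proof}

We close with three examples showing that the hypotheses above are needed.

\begin{eg}
Let $f$ be a nonzero element of the maximal ideal of $k[[z_1,\dots,z_{d-1}]]$, and let
\[
R=k[[x,y,z_1,\dots,z_{d-1}]]/(xy-f^p).
\]
This ring is normal, and it is $F$-pure by Fedder's criterion. The derivations $x\partial_x-y\partial_y$ and $\partial_{z_i}$ form a basis of $\Der_k(R)$. A logarithmic basis of $\Omega_R^{**}$ is given by $dx/x$ and the forms $d(1+z_i)/(1+z_i)$. The ideal $(x,f)$ has order $p$ in the class group, and $\rho=1$. So the condition on $p$-torsion in Theorem~\ref{LZ} is needed in every dimension.

For $f=z_1z_2$ the ring is toric, hence strongly $F$-regular, and its class group is infinite. It is therefore not a quotient singularity. Yet $\End_R(R^{1/p})$ is free over $R^{1/p}$ by (\ref{pbw}), and so it is MCM. Thus it is not enough to test $q=p$ in Corollary~\ref{quotient}(2).
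\end{eg}

\begin{eg}
Let $p=5$ and $R=k[[x,y,z]]/(x^2+y^3+z^5)$. This $E_8$ singularity is factorial \cite{Lipman69}. The derivations $\partial_z$ and $3y^2\partial_x-2x\partial_y$ form a basis of $\Der_k(R)$. So $F$-purity cannot be omitted from Theorem~\ref{LZ}.
\end{eg}

\begin{eg}
Let $p=2$ and $T=k[[y_1,\dots,y_4]]$, and put $R=T^2[y_1y_2+y_3y_4]$. Then
\[
R\cong k[[x_0,\dots,x_4]]/(x_0^2+x_1x_2+x_3x_4).
\]
This ring is $F$-pure by Fedder's criterion. It is an isolated hypersurface singularity of dimension four, hence factorial. A singular invariant ring of a finite diagonalizable group is never factorial. So the freeness of $\Der_R(T)$ cannot be omitted from Corollary~\ref{foliation}.
\end{eg}

\end{document}
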